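# A quasi-polynomial-time approximation scheme for adaptive stochastic knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2011, the best approximation ratio for adaptive stochastic knapsack has been $2+\varepsilon$. Approximation schemes were known only with an enlarged knapsack. We give a $(1+\varepsilon)$-approximation in quasi-polynomial time that respects the capacity exactly. It allows arbitrary explicitly given distributions, numbers in binary, and values correlated with sizes. Hence the problem has no constant-factor NP-hardness of approximation, unless NP has quasi-polynomial-time algorithms.

## 1. Introduction

In the stochastic knapsack problem of Dean, Goemans and Vondrák [7], each of $n$ items has a random size $X_i$ and a value, independently of the other items. A policy inserts items one at a time into a knapsack of capacity $B$ and sees each size after insertion. The first item that overflows earns nothing and ends the process. Let $\mathrm{OPT}$ be the expected value of the best adaptive policy.

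**Previous results.**

- The ratio $3+\varepsilon$ of [7] was improved to $8/3+\varepsilon$ by Bhalgat, Goel and Khanna [3], and to $2+\varepsilon$ by Bhalgat [2]. This is still the best bound in the 2026 account of Barak and Talgam-Cohen [1].
- For values correlated with sizes, Gupta, Krishnaswamy, Molinaro and Ravi [11] gave a constant ratio. Ma [13] obtained $2+\varepsilon$ for sizes in unary, which is tight for his linear program.
- Approximation schemes are known if the algorithm may use capacity $(1+\varepsilon)B$ [3, 9, 12].
- De [6] avoided this augmentation for a different, non-adaptive problem with a chance constraint, for special classes of distributions.

**The new result.** We treat a more general *sequencing problem*. Item $i$ earns $r_i(x)\ge0$ if it starts when total size $x$ has been used. Here $r_i$ is an explicitly given nonincreasing step function that vanishes for $x>B$. Sizes are independent and nonnegative, with explicit finite rational distributions. Stochastic knapsack, correlated or not, is the case
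$$r_i(x)=\mathbb E\big[\text{value}_i\cdot\mathbf 1\{x+X_i\le B\}\big].$$

> **Theorem 1.** For every $\varepsilon>0$ there is a deterministic algorithm for the sequencing problem that runs in time $2^{(\log N)^{O_\varepsilon(1)}}$ on inputs of length $N$. It outputs a randomized policy with expected reward at least $(1-\varepsilon)\mathrm{OPT}$, and a number in $[(1-\varepsilon)\mathrm{OPT},\mathrm{OPT}]$.

In particular, no constant-factor approximation of $\mathrm{OPT}$ is NP-hard unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,N})$.

The exponent grows very quickly with $1/\varepsilon$, and we do not obtain polynomial time. Even for deterministic sizes, where the sequencing problem is generalized incremental knapsack, the known scheme is quasi-polynomial [8].

**Method and credit.** The starting point is the idea by which Daskalakis, De, Diakonikolas, Moitra and Servedio [5] avoid relaxing a threshold. They cut a sum at its *critical index* (a notion due to Servedio [14]), keep the few large terms exact, and round and summarize the tail. For an adaptive policy the cut moves during the run, possibly through polynomially many scales. The proof has three parts.

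1. We track the cut online (Section 3). Dropping a random $\varepsilon$-fraction of the items pays for rounding the tail. The mean-preserving rounding itself follows [3, 12].
2. We show that a near-optimal policy can select items by *rules* from a small explicit family, with few rules applied to each item (Sections 4–6). This uses the dual expansion for optimal stopping of Goldberg and Chen [10].
3. Such a policy needs only a small sample of the items already used, which gives a dynamic program (Section 7). We maintain the sample by the standard merge-and-reduce method.

We use Freedman's inequality in the following form. For a martingale that starts at 0 and has increments at most 1, the probability of reaching $a$ while the predictable variance is at most $s$ is at most $\exp(-a^2/(2s+2a/3))$.

## 2. Weights and parameters

Scale all sizes and breakpoints to integers, and cap sizes at $B+1$. A policy can *simulate* an item by drawing its size privately and pretending to have used it. Since rewards are nonincreasing, pretending to be later than one really is never overstates a reward.

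Assume $q=1/\varepsilon$ is a large integer, and put $R=q^q$. Scale rewards so that $\max_i r_i(0)=qn$. Then $qn\le\mathrm{OPT}\le qn^2$.

**Lemma 2.** One can construct $q$ instances whose items have positive integer *weights* $v_i\ge r_i(0)$, of total $T=O_\varepsilon(n^2)$, with two properties.

- Any policy for one of them converts to a policy for the original instance without loss.
- One of them has a policy $\pi^*$ with expected reward at least $(1-3\varepsilon)\mathrm{OPT}$ that plays expected weight at most $R\cdot\mathrm{OPT}$.

*Proof.* We use a standard shifting argument. For $a\in[q]$, let $u_0=0$ and $u_k=q^{a+(k-1)q}$ for $k\ge1$. Replace item $i$ by independent copies, one for each $k$ with $u_k\le qn$. Copy $k$ has reward $(\min(r_i,u_{k+1})-u_k)^+$ and weight $u_{k+1}$. These rewards are nonincreasing and sum to $r_i$. So one can play the original item in place of the first copy requested and simulate the other copies.

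Now follow an optimal policy for the original instance. Simulate the plays with reward $r<1$, losing at most $n\le\varepsilon\mathrm{OPT}$. For any other play, use the copy with $u_k\le r<u_{k+1}$. Its weight is at most $Rr$. The loss $u_k$ is at most $\varepsilon r$ unless $\lfloor\log_q r\rfloor\equiv a\pmod q$. Averaging over $a$ proves the claim. ∎

We work with this weighted instance and again call its item set $[n]$. The symbol $\mathrm{OPT}$ keeps its original meaning. Write $v(J)=\sum_{i\in J}v_i$, and let $L$ satisfy $\mathrm{OPT}\le2^L<2\,\mathrm{OPT}$. The algorithm tries all $a$ and $L$.

Fix an integer $\ell=\Theta_\varepsilon(\log N)$. We take it larger than any required constant depending on $\varepsilon$, and so large that $T$, $2^L$ and the length of the scaled instance are at most $2^{\ell/4}$. Put
$$\delta=\varepsilon/R,\quad \eta=\ell^{-2},\quad b=\ell^{-3},\quad K=\ell^5,\quad M=\ell^6,\quad M'=9\ell^7,\quad \Lambda=\ell^{11}.$$
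Note that $\delta$ is a constant.

## 3. A clock that tracks the critical index

A *clock* is a pair $(x,\tau)$ consisting of an integer time and a *scale*, which is a power of two. It starts at $(0,1)$.

A *trial* of item $i$ draws a fresh copy of $X_i$ and rounds it to a size $s$. If $X_i\ge\tau$, then $s=X_i$. Otherwise $s=\tau$ with probability $X_i/\tau$, and $s=0$ with the remaining probability. The *outcome* of the trial is one of the following.

- If $s=0$, the outcome is *quiet* and the clock does not change.
- If $s>0$, the outcome is an *event of size $s$*, of one of two kinds. With probability $1-1/M$, the clock becomes $(x+s,\tau)$. With probability $1/M$, it becomes $(x+2K\tau',\tau')$, where $\tau'$ is the least power of two exceeding $s$.

The probability of an event is
$$p_i(\tau)=\mathbb E\min(X_i/\tau,1),$$
which is nonincreasing in $\tau$.

One may also *wait*. This moves the clock to $(x',\tau)$ with $x'>x$, or to $(x',\tau')$ with $\tau'>\tau$ and $x'\ge x+K\tau'$. Waiting can reproduce any event. It can also take the result of an event to the result of any larger event of the same kind.

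All clocks considered satisfy $\tau=1$ or $x\ge K\tau$. Everything ends when $x>B$. The *load* of a sequence of trials is the sum of $p_i(\tau)$ over these trials, evaluated at the current scale $\tau$.

**Lemma 3.**

(a) Consider any adaptive sequence of trials and waits, from any clock. With probability at least $1-e^{-\ell}$, at all times the load is at most $M'$ and the sum of the drawn sizes $X_i$ is at most $x$.

(b) Follow $\pi^*$, but independently drop each item with probability $\varepsilon$, drawing its size privately. Make a trial of every other item and collect $r_i(x)$, where $x$ is the clock time. This earns at least $1-3\varepsilon$ times the expected reward of $\pi^*$.

*Proof.* (a) Fix a power of two $\theta$. A trial at scale at most $\theta$ raises the scale above $\theta$ with probability $\Pr[s\ge\theta]/M$. So, except with probability $e^{-2\ell}$, the sum of $\Pr[s\ge\theta]$ over all such trials is at most $2M\ell+1$.

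For a trial made at scale $\tau_0\le\tau$,
$$p_i(\tau)=\mathbb E\min(s/\tau,1)\le\sum_{\tau_0\le\theta\le\tau}\frac{2\theta}{\tau}\Pr[s\ge\theta],$$
where $\theta$ ranges over powers of two. Hence the load is at most $4(2M\ell+1)\le M'$.

At a scale $\theta>1$, the sum of $(X_i-s)/\theta$ is a martingale. On the event above, its predictable variance is at most $2M\ell+1$. By Freedman's inequality it stays below $K-1$, except with probability $e^{-2\ell}$. Entering scale $\theta$ added at least $K\theta$ to $x$. This covers the rounding error, and also the size $s<\theta$ of the event, if any, that caused the raise. There is no rounding at scale 1. A union bound over scales finishes the proof.

(b) Condition on the run of $\pi^*$ and fix one of its plays. Let $\theta$ be the least power of two for which
$$\mu:=\sum_{i\text{ played earlier}}\min(X_i/\theta,1)\le\varepsilon M.$$
This is the critical-index cut: at most $\varepsilon M$ earlier sizes exceed $\theta$. The scale exceeds $\theta$ before our play with probability at most $\mu/M\le\varepsilon$. Suppose it does not.

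If $\theta=1$, the clock time is at most the true time of $\pi^*$.

If $\theta>1$, then $\mu>\varepsilon M/2$. Apart from raises, an earlier item adds at most $(X_i-\theta)^++\theta\xi_i$ to the clock, where $\xi_i=\mathbf 1\{i\text{ is kept}\}\min(s_i/\theta,1)$. While the scale is at most $\theta$, the conditional mean of $\xi_i$ is $(1-\varepsilon)\min(X_i/\theta,1)$. Chebyshev's inequality for the stopped martingale gives $\sum\xi_i\le(1-\varepsilon/2)\mu$, except with probability $4/(\varepsilon^2\mu)\le\varepsilon$. Raises add at most $4K\theta\le\varepsilon\mu\theta/2$. So again the clock time is at most the true time.

Finally, the play itself is kept with probability $1-\varepsilon$. ∎

## 4. Many stopping problems, few rules

Let $Z(0),\dots,Z(t_*)\in[-1,1]^n$ be adapted to a discrete filtration that is trivial at time 0, where $t_*$ is an almost surely finite stopping time. Write $\mathbb E_t$ for conditional expectation at time $t$. Put $Z(t_*+1)=0$ and
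$$Y_i(t)=\sup_{\nu\ge t}\mathbb E_t Z_i(\nu)\ \ge0,$$
where $\nu\le t_*+1$ ranges over stopping times.

A division into *$\alpha$-stages* splits time into intervals, each beginning at a stopping time, so that $Z(t')\le Z(t)+\alpha$ in every coordinate whenever $t\le t'$ lie in the same interval.

**Lemma 4.** There are constants $\alpha,c>0$, depending only on $\delta$, with the following property. Let $\mathcal Z\subset[-1,1]^n$ be a finite list, and let $H\ge\max(2,\ln n,\ln|\mathcal Z|)$. With $\exp(H^c)$ arithmetic operations, one can list a family $\mathcal F_0$ of subsets of $[n]$ that works as follows.

Suppose every $Z(t)$ is within $\alpha$ of $\mathcal Z$ in sup norm, and there are at most $H$ $\alpha$-stages in expectation. Then there is a stopping time $\zeta$ with $\Pr[\zeta\le t_*]\le1/4$. Before $\zeta$ there are at most $H^c$ stopping times, called *checkpoints*, each announcing a set in $\mathcal F_0$. For $t<\zeta$:

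1. If $i$ is in a set announced at time $t$, then $Z_i(t)\ge Y_i(t)-4\delta$.
2. If $Z_i(t)\ge Y_i(t)-\delta$, then $i$ is in a set announced at or before time $t$.

*Proof.* Following [10], define coordinatewise
$$P^0\equiv1,\qquad m^k=\min_t\big(P^k(t)-Z(t)\big),\qquad P^{k+1}(t)=P^k(t)-\mathbb E_t m^k .$$
By induction, $P^k$ is a martingale with $P^k\ge Z$, and $1\ge m^0\ge m^1\ge\dots\ge0$. Evaluating at time $t_*+1$ gives $\sum_k m^k\le1$. So $P:=P^{1/\delta}$ satisfies $P\ge Y$, and in each coordinate $\min_t(P_i(t)-Z_i(t))\le\delta$.

Say that a process is *tracked with error $a$* if there is an adapted process that

- takes values in a list of size $\exp(H^{O(1)})$ computable from $\mathcal Z$,
- changes at most $H^{O(1)}$ times, and
- with probability at least $1-a$, is always within $a$ of the given process in sup norm.

*Claim.* Suppose that, with probability at least $1-a$, a random vector $m\in[0,1]^n$ is within $a$ of a random member $\hat m\in[0,1]^n$ of such a list. Then $\mathbb E_t m$ is tracked with error $O(\sqrt a)$.

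To prove this, note that $\mathbb E\|m-\hat m\|_\infty\le2a$. By Doob's maximal inequality it suffices to track $\mathbb E_t\hat m$. Make an update whenever this vector has moved by more than $a$ since the last update. The conditional law of $\hat m$ has then moved by more than $a$ in total variation. By Pinsker's inequality and the chain rule, the expected number of updates is at most the entropy of $\hat m$ divided by $2a^2$, which is $H^{O(1)}$. Stop updating after $1/a$ times that many updates. At each update, Hoeffding's inequality gives an average of $O(H/a^2)$ list members within $a$ of $\mathbb E_t\hat m$. This proves the claim.

Now suppose $\hat P^k$ tracks $P^k$ with error $a_k$. Take as checkpoints the starts of stages and the changes of $\hat P^k$. With probability at least $1-\alpha$ there are $H^{O(1)}$ of them. Let $\hat Z(t)$ be a member of $\mathcal Z$ nearest to $Z(t)$, with $\hat Z(t_*+1)=0$.

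Between checkpoints, $\hat P^k$ is constant and $Z$ rises by at most $\alpha$. So when tracking succeeds, $m^k$ is within $O(a_k+\alpha)$ of the coordinatewise minimum of $\hat P^k-\hat Z$ over the checkpoints and time $t_*+1$. These minima, clipped to $[0,1]$, lie in a list of size $\exp(H^{O(1)})$. By the claim, $P^{k+1}$ is tracked with error $O(\sqrt{a_k+\alpha})$.

There are $1/\delta$ steps in this induction. So for a small enough constant $\alpha\le\delta/10$, some $\hat P$ tracks $P$ with error $\delta/10$. At each checkpoint for $\hat P$, announce
$$\{i:\hat P_i-\hat Z_i\le3\delta\}.$$
Let $\zeta$ be the first time that tracking fails or that the number of stages exceeds $H/\alpha$. Property 1 follows from $P\ge Y$.

For property 2, let $\nu$ be the first time at which $P_i-Z_i\le\delta$. If $\nu\ge t$, then $Y_i(t)\ge P_i(t)-\delta$, so $P_i(t)-Z_i(t)\le2\delta$. In either case, $P_i-Z_i\le2\delta$ at some time up to $t$. The last checkpoint at or before that time announces $i$. ∎

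**The lists we use.** Let $S(k,\theta)=\{i:v_i\ge2^kp_i(\theta)\}$, for $0\le k\le\ell$ and a scale $\theta$. Let $\mathcal R$ consist of $\emptyset$ and all intersections of at most $2\ell$ such sets.

A *cost function* $h$ on outcomes is zero on the quiet outcome and nondecreasing in the size for each kind of event. Its values lie in $\{0\}\cup\{b(1+b)^m:m\ge0\}$ and are at most $2T$. Event sizes are support points or powers of two, so there are $\exp(O(\ell^5))$ cost functions.

Any function $D$ from outcomes to $[0,T]$ that is zero on the quiet outcome and has the same monotonicity can be rounded up to a cost function $h$ with
$$D\le h\le(1+b)D+b.\tag{1}$$

Write $o_i$ for the outcome of a trial of $i$ at scale $\tau$. A *gain vector* is a vector of the form
$$z_i=r_i(x)-\mathbb E\,h(o_i),$$
for some $x$, $\tau$ and cost function $h$.

For a gain vector $z$ and a set in $\mathcal R$, form the vector that equals $\max(-1,z_i/v_i-5\delta)$ on the set and $-1$ elsewhere. Let $\mathcal Z$ list all these vectors. Apply Lemma 4 with $H=\ell^{24}$, and put
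$$Q=\lceil H^c\rceil,\qquad\varphi=b^2/Q,\qquad C=1+\Lambda/\varphi.$$

Let $\mathcal F$ consist of $[n]$, all singletons, and all sets
$$F\cap\{i:v_i\le b2^k/2\}\cap[m]\qquad(F\in\mathcal F_0,\ k\le L,\ m\le n).$$
Then $Q$, $C$ and $\ln|\mathcal F|$ are all $\ell^{O_\varepsilon(1)}$.

## 5. A sequence of games

We define one-player games $G_0,\dots,G_{L+1}$. In $G_0$ any item can be played at any time. In $G_{L+1}$ items can be played only through rules.

A state of $G_j$ consists of:

- a clock and a set of *marked* items;
- sets $[n]=R_0\supseteq R_1\supseteq\dots\supseteq R_j$;
- a scale $\theta_k$ and a counter $c_k$ for each $k<\min(j,L)$.

Initially nothing is marked, $R_k=\emptyset$ for $k\ge1$, $\theta_k=1$ and $c_k=0$. The set $R_{L+1}$ is always empty. The items of $R_k\setminus R_{k+1}$ have *level $k$*.

The player may stop, wait, or make one of the following moves. Each has a *volume*, and waits have volume zero.

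**Free move.** Choose an unmarked $i\in R_j$. Mark it, collect $r_i(x)$, pay a *surcharge* $5\delta v_i$, and make a trial of $i$. The volume is $v_i$.

**Rule of level $k<j$.** Choose $F\in\mathcal F$. Its *block* $J$ is the set of unmarked level-$k$ items in $F$. The rule is legal if $v(J)\le b2^k$. It is also legal if $F=\{i\}$ and either $v_i\le\Lambda2^k$ or $k=L$. Mark all of $J$, and then do one of two things.

- *Run* the rule. Try the items of $J$ in index order, collecting $r_i(x)$ for each, up to and including the first event. The volume is $\varphi2^k+v(J)$.
- *Void* the rule, trying nothing. The volume is $\varphi2^k+\Lambda v(J)$.

**Promotion of level $k<\min(j,L)$.** Replace $\theta_k$ by any scale in $[\theta_k,\tau]$, and set $R_{k+1}=R_k\cap S(k+1,\theta_k)$. Unmark the marked items that remain at level $k$, and pay their total weight as a *charge*. The volume is $2^k$ plus the charge.

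A level-$k$ rule adds $2^k$ to every counter $c_m$ with $m\ge k$. A level-$k$ promotion resets $c_k$ to zero and adds $2^k$ to every $c_m$ with $m>k$. No move may make $c_m>C2^m$.

Finally, the player pays a *tax* of $\lambda_j=(L+2-j)\eta\in[\eta,1/\ell]$ per unit of volume. Let $\operatorname{val}(G_j)$ be the optimal expected net payoff.

The sets $R_k$ only grow, and they belong to $\mathcal R$. Moreover,
$$p_i(\tau)\le v_i/2^k\qquad\text{for } i\in R_k.\tag{2}$$

**Lemma 5.** We have $\operatorname{val}(G_0)\ge(1-12\varepsilon)\mathrm{OPT}$. Conversely, any strategy in $G_j$, from any state, yields a real policy with expected reward at least $\mathbb E[\text{rewards}-\text{charges}]-1$.

*Proof.* Lemmas 2 and 3(b) give reward at least $(1-6\varepsilon)\mathrm{OPT}$. Surcharges and taxes total at most $6\delta R\cdot\mathrm{OPT}=6\varepsilon\mathrm{OPT}$.

For the converse, use the real item in its first trial and simulate it in later trials. Each later trial of $i$ is preceded by a charge of $v_i$, which covers its reward. By Lemma 3(a), real time never exceeds clock time, except with probability $e^{-\ell}$. That exception costs at most $Te^{-\ell}\le1$. ∎

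The converse uses only the fact that each repeated trial of an item follows a charge for it.

## 6. Replacing free moves by rules

**Proposition 6.** For $0\le j\le L$, we have $\operatorname{val}(G_{j+1})\ge\operatorname{val}(G_j)-\eta2^j$.

The plan is to play level-$j$ items early, at the checkpoints of Lemma 4. This loses at most $5\delta$ per unit of weight, which equals the surcharge that a rule saves. So the constant error $\delta$ does not accumulate over the levels. Fix $j$ throughout this section.

### 6.1 An auxiliary game

The game $G^+$ is $G_j$ with two additions, which limit how long a mark can matter.

- A *dummy move* has volume $v_i$, for any chosen $i$. It is taxed and does nothing else.
- After a move of volume $w$ and its outcome, draw $u$ uniformly from $(0,1)$. Let $k$ be the largest element of $\{j,\dots,\ell\}$ with $u\le w/(\Lambda2^k)$. If there is such a $k$, a *tick of order $k$* occurs.

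At a tick of order $k<\ell$, the *eligible* items are those outside $S(k,\tau)$. At a tick of order $\ell$, all items are eligible. The player may then unmark, at no cost, any set of eligible items that were marked by free moves and have total weight at most $2M'2^k$.

The expected weight unmarked after a move of volume $w$ is at most
$$(\ell+1)\cdot2M'w/\Lambda=O(bw),\tag{3}$$
which is less than half the tax. Rewards minus charges are at most $T$ plus the weight unmarked at ticks. So a strategy with infinite expected length has payoff $-\infty$.

Thus $G^+$ is a finite decision process in which stopping is always allowed and nonterminating strategies have payoff $-\infty$. Such a process has an optimal stationary strategy of finite expected length, and its value function $V$ satisfies Bellman's equation [4]. We have $0\le V\le T$, and $V\ge\operatorname{val}(G_j)$ at the initial state. We use two further facts.

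**(A)** Waiting does not increase $V$. Unmarking an item of $R_j$ does not decrease $V$, since the player can ignore the item.

**(B)** Adding a free-move mark to $i\in R_j$ decreases $V$ by at most $v_i$. Indeed, the player can replace the next free move on $i$ by a wait that reproduces a privately drawn outcome, followed by a dummy move.

Let $\sigma\oplus o$ be the state $\sigma$ with its clock advanced by the outcome $o$, and put
$$D_\sigma(o)=V(\sigma)-V(\sigma\oplus o).$$
By (A), the rounding (1) applies to $D_\sigma$.

### 6.2 The value of delaying an item

Fix a state $\sigma_0$. The *script* is the random run $\sigma_0,\sigma_1,\dots,\sigma_{t_*}$ of an optimal strategy. Write $(x_t,\tau_t)$ for its clocks and $D_t=D_{\sigma_t}$.

An item is *live* if it was in $R_j$ at time 0 and has not been eligible at any tick so far. For live $i$, put
$$Z_i(t)=\max\Big(-1,\ \frac{r_i(x_t)-\mathbb E D_t(o_i)}{v_i}-5\delta\Big).$$
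For other items put $Z_i(t)=-1$. The set of live items belongs to $\mathcal R$. So by (1), $Z(t)$ is within $3b\le\alpha$ of $\mathcal Z$.

**Lemma 7.** The process $Z$ has at most $H$ $\alpha$-stages in expectation.

*Proof.* Let $W_t$ be the total volume before time $t$, and let $U_t$ be the total weight unmarked at ticks before time $t$.

Let $s\le t$. Let $\sigma$ and $\sigma'$ agree with $\sigma_s$ and $\sigma_t$ respectively, except for their clocks. Suppose the clock of $\sigma'$ has scale at least $\tau_t$, and that it equals the clock of $\sigma$ or can be reached from it by waiting. Then
$$V(\sigma)\ge V(\sigma')-\Lambda(W_t-W_s)-(U_t-U_s).\tag{4}$$
To see this, wait, and then repeat the script's rules and promotions between $s$ and $t$, voiding every rule. This costs at most $\Lambda(W_t-W_s)$. The resulting state differs from $\sigma'$ only in free-move marks, and its additional marks weigh at most $U_t-U_s$. Now apply (A) and (B).

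By (4), the process $\Phi_t=\Lambda W_t+U_t-V(\sigma_t)$ is nondecreasing. Also by (4),
$$D_s(o)-D_t(o)\le\Phi_t-\Phi_s\quad\text{for every event $o$ of size at least }\tau_t.\tag{5}$$
By Bellman's equation and (3), a move of volume $w$ increases $\Phi$ by at most $(\Lambda+2)w$ in expectation.

Let *phase $k$* consist of the times at which $k$ is the maximum of $j$ and the tick orders so far. In phase $\ell$ no item is live, so one stage suffices. In a phase $k<\ell$ the live set is constant, and live items satisfy $p_i(\tau_t)\le v_i/2^k$.

A move of volume $w$ ends phase $k$ with probability at least $\min(1,w/(\Lambda2^{k+1}))$. So the moves of the phase with $w<\Lambda2^{k+1}$ have expected total volume at most $\Lambda2^{k+1}$, and any other move ends the phase. Hence the expected increase of $\Phi$ within the phase is $O(\Lambda^22^k)$.

Start a new stage at the beginning of each phase. Also start one at time $t$ if $Z_i(t)>Z_i(s)+\alpha$ for some $i$ and some earlier time $s$ in the current stage. Trials at times $s$ and $t$ have the same outcome law if $\tau_s=\tau_t$. In any case they agree when $X_i\ge\tau_t$. So by (5), such a rise has one of two causes:

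- (i) $\Phi_t-\Phi_s>\alpha2^k$;
- (ii) $\tau_s<\tau_t$, and $D_s(o)>\alpha2^k$ for some event $o$ of size less than $\tau_t$.

Suppose three consecutive stages of the phase end for cause (ii), at times $t<t'<t''$. Take $s$ and $o$ from the first of them. Each of the three stages raised the scale, so
$$x_{t''}\ge x_s+2K\tau_t+K\tau_{t''}.$$
Therefore the clock of $\sigma_{t''}$ can be reached from that of $\sigma_s\oplus o$ by waiting. By (4), $\Phi_{t''}-\Phi_s\ge D_s(o)>\alpha2^k$.

So $\Phi$ grows by at least $\alpha2^k$ over any three consecutive stages completed within the phase. The expected number of stages is therefore $O(\ell\Lambda^2/\alpha)\le H$. ∎

Call an item *small* if $v_i\le b2^j/2$.

**Lemma 8.** Suppose the script makes a free move on a small live item $i$ at time $t$. Let
$$\Delta=V(\sigma_t)-\big(\mathbb E_t[V(\sigma_{t+1})\mid\text{quiet}]-\lambda_jv_i\big).$$
Then $\Delta\le(Z_i(t)+3b)v_i$, and $Z_i(t)\ge Y_i(t)-\delta$.

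*Proof.* By Bellman's equation, $\Delta$ equals $r_i(x_t)-5\delta v_i$ minus the expected loss in $V(\sigma_{t+1})$ caused by the outcome, compared with a quiet outcome.

Use the same tick in both cases. If there is a tick, the loss is nonnegative, because after a quiet outcome one can unmark the same items and then wait. With probability at least $1-b$ there is no tick. In that case, by (A) and (B), the loss from an event $o$ is at least $D_t(o)-v_i$. Since $p_i\le b$,
$$\Delta\le r_i(x_t)-5\delta v_i-(1-b)\,\mathbb E D_t(o_i)+bv_i\le(Z_i(t)+3b)v_i.$$

For the second claim, we may assume $Y_i(t)=\mathbb E_tY_i(t+1)$, since otherwise $Y_i(t)=Z_i(t)$. Consider the following deviation. Make a dummy move of volume $v_i$, and follow the script as if the outcome had been quiet. Play $i$ at an optimal stopping time for $Z_i$, unless that time is $t_*+1$. Continue optimally afterwards.

At that stopping time $Z_i\ge0$, so $i$ is live and still marked in the script. Playing it gains $(Z_i-\lambda_j)v_i$ over the script's value. Conditioning on a quiet outcome lowers the mean of $Y_i(t+1)$ by at most $b$. Optimality of the script therefore gives
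$$\Delta\ge(Y_i(t)-b-\lambda_j)v_i.$$
Since $4b+\lambda_j\le\delta$, the claim follows. ∎

### 6.3 Rounds

We construct an *auxiliary run* in $G^+$ together with an *official run* in $G_{j+1}$. They have the same clock and the same state below level $j$. Every item marked in the auxiliary run is also officially marked. Level $j$ is defined using the official set $R_{j+1}$.

The auxiliary run proceeds in *rounds*. Each round takes a fresh script from the current state, with the checkpoints and the time $\zeta$ given by Lemmas 4 and 7. Let $I$ be the set of small level-$j$ items that are unmarked in the auxiliary run when the round starts. The round follows the script, with two changes.

- **Early trials.** At a checkpoint, before the script's next move, form a block from the announced items of $I$ not yet tried. Add them in index order, stopping once the round's blocks reach total weight $b2^j/2$. Play the block by free moves up to the first event, ignoring any ticks these moves cause. Play the officially unmarked items first, in index order.
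- **Skips.** Call an item that was tried early *outstanding* while it is live and the script has not yet asked for it. When the script asks for an outstanding item $i$, make a dummy move of volume $v_i$ and report a quiet outcome to the script. At a script tick, unmark the script's choice together with the outstanding items that become eligible.

The round ends as soon as any of the following happens:

- its blocks have reached weight $b2^j/2$;
- an early trial has an event;
- the script has a tick, or makes a promotion of level $j-1$;
- the official run makes a promotion of level $j$ (see Section 6.4);
- time $\zeta$ is reached.

After an official level-$j$ promotion, we unmark in the auxiliary run the items that were unmarked officially. By (A), this does not decrease $V$. Both runs end if the script stops, or if the load of the auxiliary run exceeds $M'$ after a move or block.

The early trials of one round weigh at most $b2^j$. By (2), their event probabilities sum to at most $b$. So from any time on, skips change the law of the script by at most $b$ in total variation.

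By Lemma 8 and property 2 of Lemma 4, **every request of the script for an item of $I$ during the round is a skip.**

**Lemma 9.** For a round starting at $\sigma_0$,
$$\mathbb E[\text{payoff}+V(\text{final state})]\ge V(\sigma_0)-5\delta\,\mathbb E[\text{weight tried early}]-Te^{-\ell}.$$

*Proof.* Extend the round to a complete strategy. If an early trial had an event, continue optimally. Otherwise follow the script to its end, with skips and the additional unmarking, but with no more early trials. The left side is at least the value of this strategy.

The unmarking at a tick is legal whenever the load is at most $2M'$. Indeed, every free-move mark comes from a trial, and eligible items at order $k<\ell$ have $v_i<2^kp_i(\tau)$. At order $\ell$, the allowance exceeds $T$. The load was at most $M'$ when the round began, so by Lemma 3(a) it exceeds $2M'$ with probability at most $e^{-\ell}$. If it does, stop, losing at most $T$.

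Until an early event occurs, the actual state is the script's state with the outstanding items marked as well. Consider the payoff so far plus $V$ of the script's state. After an early event, use $V$ of the actual state instead.

Ordinary script moves preserve this quantity in expectation. An early trial of $i$ at time $t$ changes it in expectation by at least
$$(Z_i(t)-\lambda_j)v_i-p_i\,b2^j\ \ge\ (Z_i(t)-\lambda_j-b)v_i.$$
Here we used (B), and the fact that $Z_i(t)\ge-4\delta$ is not clipped.

A later skip of $i$, at time $\nu$, lowers the quantity by at most $(Z_i(\nu)+3b)v_i$ in expectation, by Lemma 8. By the definition of $Y_i$ and the total variation bound, the expected loss from this possible skip is at most $(Y_i(t)+4b)v_i$.

By property 1 of Lemma 4, the net loss for item $i$ is at most $(4\delta+\lambda_j+5b)v_i\le5\delta v_i$. ∎

### 6.4 The official run

The official run copies waits, and copies rules and promotions of levels below $j$. It omits dummy moves. It reproduces the auxiliary run's free moves as follows.

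- A trial of an officially marked item is a *duplicate*. Reproduce its outcome by waiting, and forgo its reward.
- Copy a free move on an unmarked item of $R_{j+1}$.
- The officially unmarked part of an early block is the block of a legal level-$j$ rule, by the definition of $\mathcal F$. Run that rule.
- Every remaining free move is on a level-$j$ item $i$ that is not small. Run the singleton rule if it is legal. Otherwise $j<L$ and $v_i>\Lambda2^j$. In that case first promote, which puts $i$ in $R_{j+1}$. Then make the free move and end the round.

If $j<L$, also promote whenever $c_j>(C-1)2^j$ after a move or block. This keeps the counter legal. All level-$j$ promotions use $\theta_j=\tau$.

*Proof of Proposition 6.* Let $\mathcal V$ be $2^j$ plus the expected volume of the auxiliary run. Let $n_1$, $n_2$ and $n_3$ be the expected numbers of rounds, level-$j$ rules and level-$j$ promotions.

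A round ends at $\zeta$ with conditional probability at most $1/4+b\le1/2$. Rounds that end by reaching the weight limit, by an early event, by a tick or by a level-$(j-1)$ promotion can be counted against volume. Moves of lower levels add at most $\mathcal V/\varphi$ to $c_j$ in expectation. Therefore
$$n_1\le\frac{n_1}2+O\Big(\frac{\mathcal V}{b2^j}\Big)+n_3,\qquad n_2\le Qn_1+\frac{2\mathcal V}{b2^j},\qquad n_3\le\frac{\mathcal V/\varphi+2^jn_2}{(C-1)2^j}+\frac{\mathcal V}{\Lambda2^j}.$$
Since $\varphi=b^2/Q$ and $C-1=\Lambda/\varphi$, these inequalities give
$$n_1=O\Big(\frac{\mathcal V}{b2^j}\Big),\qquad\varphi2^jn_2=O(b\mathcal V),\qquad n_3=O\Big(\frac{\mathcal V}{\Lambda2^j}\Big).\tag{6}$$

Sum Lemma 9 over the rounds. Stopping because of excess load costs at most another $Te^{-\ell}\le b^2$. So the auxiliary run has expected payoff at least
$$\operatorname{val}(G_j)-5\delta\,\mathbb E[\text{weight tried early}]-O(b\mathcal V).$$

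The official run pays no surcharge on early trials, which cancels the middle term. It also saves at least $\eta$ in tax per unit of auxiliary volume. It has three additional costs, each $O(b\mathcal V)$ in expectation.

1. **Extra tax on level-$j$ rules.** The fixed part is bounded by (6). The rest is tax on items left untried after an event. By (2), a block with more than one item is interrupted with probability at most $b$. So the expected weight left untried in this way, over all levels, is $O(b\mathcal V)$.

2. **Duplicates.** Each duplicate corresponds to an earlier unmarking at a tick, or to an item left untried in an early block. By (3) and item 1, their expected weight is $O(b\mathcal V)$.

3. **Level-$j$ promotions.** Each costs at most $2^j$ plus twice its charge. Charged items satisfy $v_i<2^{j+1}p_i(\tau)$. Those that have ever been tried therefore weigh at most $2^{j+1}M'$ per promotion, which gives $O(M'\mathcal V/\Lambda)$ in total. Every other charged mark was made by a voided or interrupted rule, and is charged only once. Such marks have expected weight at most $\mathcal V/\Lambda+O(b\mathcal V)$.

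Since $b=\eta/\ell$, the official payoff is at least
$$\operatorname{val}(G_j)+\eta(\mathcal V-2^j)-O(b\mathcal V)\ \ge\ \operatorname{val}(G_j)-\eta2^j+\eta\mathcal V/2.$$

To justify finiteness, first cut the runs off after a fixed number of rounds. All the estimates hold, with an extra loss of $T$ times the probability of being cut off. The official payoff is at most $T$, so $\mathcal V$ and $n_1$ are bounded uniformly in the cutoff. Hence the probability of being cut off tends to zero. ∎

## 7. Solving the last game

From now on, $V$ is the value function of $G_{L+1}$, whose tax rate is $\eta$. By Lemma 5, $0\le V\le2^{L+1}$. Put $\omega=\eta\varphi/4$.

The dynamic program keeps one more counter, $c_L$, which sums $2^{\text{level}}$ over all rules and promotions. It requires $c_L\le C2^L$. It remains to compress the set of marked items and the time $x$.

### 7.1 Sketching the marks

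A *level-$k$ session* is the period between consecutive level-$k$ promotions. The first session starts with the game, and level $L$ has only one. A session contains at most $C$ level-$k$ rules and at most $2C$ promotions of level $k-1$.

Let $E_k$ be the union of the sets $F\cap(R_k\setminus R_{k+1})$ used by the level-$k$ rules of the current session. Let $A$ range over the sets of marked items promoted into level $k$ during this session. These sets are disjoint. The indicator vector of the marked level-$k$ items is
$$m_k=\mathbf 1_{E_k}+(1-\mathbf 1_{E_k})\sum_A\mathbf 1_A.$$
We store the sets that make up $E_k$ exactly. We replace each $\mathbf 1_A$ by a nonnegative vector, its *sketch*, and call the resulting estimate $\hat m_k$.

A *test of rank $d$* is obtained as follows. Start from $v$, or from $z^+$ for a gain vector $z$. Multiply it by at most $d$ indicators of sets $F\cap(R'\setminus R'')$ or of their complements, where $F\in\mathcal F$ and $R',R''\in\mathcal R$. Every test $f$ satisfies $0\le f\le v$.

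Put $d_k=(L-k)(C+1)$ and $\xi=\omega/(2C)$. At a level-$k$ promotion, we choose a sketch that agrees with $\hat m_k\mathbf 1_{R_{k+1}}$ to within $\xi2^k$ on all tests of rank $d_k$.

The dynamic program allows a rule if its estimated block weight is at most $(b+\omega)2^k$, or if it meets the game's singleton condition.

**Lemma 10.** The sketches can be chosen deterministically from a fixed list of size $\exp(\ell^{O_\varepsilon(1)})$. Along every allowed sequence of moves,
$$|\langle\hat m_k-m_k,f\rangle|\le\omega2^k\quad\text{for all tests $f$ of rank }d_k+1.\tag{7}$$
In particular, every legal rule passes the weight check, and every allowed block is a singleton or has weight at most $2b2^k$.

*Proof.* We use induction on the number of moves. Say that a move *feeds* $m_k$ if it is a level-$k$ rule or a level-$(k-1)$ promotion of the current session, or if it fed $m_{k-1}$ at the time of such a promotion.

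Let $s_k$ be the start of the current level-$k$ session, and let $s_{k+1}$ be the present. Going downward, let $s_{m-1}$ be the start of the level-$(m-1)$ session in progress at $s_m$. Every feeding move lies between $s_m$ and $s_{m+1}$ for some $m\le k$, and is counted by $c_m$. That interval lies within one level-$m$ session. Hence
$$\sum_{\text{feeding moves}}2^{\text{level}}\le\sum_{m\le k}C2^m\le2C2^k.\tag{8}$$

If $f$ has rank $d_k+1$, then $f(1-\mathbf 1_{E_k})$ has rank $d_{k-1}$. The error of a sketch on this test is at most $\xi2^{k-1}$, plus the error of the corresponding $\hat m_{k-1}$ on a test of rank $d_{k-1}+1$. Unfolding this recursion and using (8) gives (7).

It remains to find the sketch at a promotion of level $k<L$. An allowed rule of level $m\le k$ marks weight at most $\Lambda2^m$. So (7) and (8) give
$$\langle\hat m_k,v\rangle\le W:=3C\Lambda2^k.$$
Let $y=\hat m_k\mathbf 1_{R_{k+1}}$. Draw a random vector that equals $(W/v_i)e_i$ with probability $y_iv_i/W$, and is zero with the remaining probability. Its mean is $y$, and its inner product with any test lies in $[0,W]$.

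There are $\exp(\ell^{O_\varepsilon(1)})$ tests of rank $d_k$, and $W/(\xi2^k)=\ell^{O_\varepsilon(1)}$. By Hoeffding's inequality, some average of $\ell^{O_\varepsilon(1)}$ draws is a valid sketch. Find the first one by exhaustive search. ∎

An *abstract state* $a$ consists of the sets $R_k$, the scales $\theta_k$, the counters, and the rule sets and sketches of the current sessions. There are $\exp(\ell^{O_\varepsilon(1)})$ abstract states. A rule or promotion determines the next abstract state $a'$, whatever its outcome.

### 7.2 The dynamic program

We compute $\hat V(a,x,\tau)$ in decreasing order of $c_L$, with $\hat V=0$ for $x>B$. Let $\Gamma(a,x,\tau)$ be the maximum of 0 and the following scores of allowed moves, where $k$ is the level of the move.

- A voided rule scores $\hat V(a',x,\tau)$.
- A promotion scores $\hat V(a',x,\tau)-(\text{estimated charge})-\omega2^k$.
- A rule $F$ together with a cost function $h$ scores
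$$(1-2b)(\hat z-\omega2^k)+\min_o\big[\hat V(a',(x,\tau)\oplus o)+h(o)\big].\tag{9}$$

In (9), the minimum ranges over the quiet outcome and all events of size at least $\tau$. The vector $z$ is the gain vector of $(x,\tau,h)$, and
$$\hat z=\langle1-\hat m_k,\ z^+\mathbf 1_{F\cap(R_k\setminus R_{k+1})}\rangle$$
is the estimate of $z^+(J)$ for the block $J$. To execute this move, mark all of $J$ but try only the items with $z_i>0$, up to the first event.

We store the dependence on $x$ as a step function. Fix $a$, $\tau$, and a multiple $u$ of $\omega$ in $(0,2^{L+2}]$. If $\Gamma\ge u$ at the smallest valid time for scale $\tau$, use binary search to find an $x_u\le B$ such that $\Gamma(a,x_u,\tau)\ge u$, and either $x_u=B$ or $\Gamma(a,x_u+1,\tau)<u$. Store the clock $(x_u,\tau)$, the value $u$, and the best move there. The search does not require $\Gamma$ to be monotone.

Define $\hat V(a,x,\tau)$ to be the largest value $u$ stored for $a$ whose clock equals $(x,\tau)$ or can be reached from it by waiting. If there is none, $\hat V(a,x,\tau)=0$. The resulting strategy waits until that clock and makes the stored move, or stops if there is none.

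**Lemma 11.** Along the strategy, expected future rewards minus charges are at least $\hat V$. Moreover, if a game state $\sigma$ with clock $(x,\tau)$ has the marks produced by an allowed sequence of moves leading to $a$, then
$$\hat V(a,x,\tau)\ge V(\sigma)-\omega c_L.$$

*Proof.* Both claims follow by backward induction on $c_L$.

For the first claim, voided rules are immediate, and promotions follow from (7). In a move scored by (9), each item of $J$ with $z_i>0$ is reached with probability at least $1-2b$, by (2) and Lemma 10. If $o$ is the outcome of the move, then
$$\mathbb E[\text{rewards}-h(o)]\ge(1-2b)z^+(J)\ge(1-2b)(\hat z-\omega2^k).$$
Adding the minimum in (9) proves the claim.

For the second claim, if $c_L>(C-1)2^L$, then $\omega c_L\ge2^{L+1}\ge V(\sigma)$ and there is nothing to prove. The same holds if stopping is optimal.

Otherwise an optimal strategy waits, possibly not at all, until some clock $(x',\tau')$, and then makes a rule or promotion of level $k$. By monotonicity, the same move has value at least $V(\sigma)$ at every valid clock $(x'',\tau')$ with $x''\le x'$. We show that at each such clock,
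$$\Gamma(a,x'',\tau')\ge V(\sigma)-\omega c_L+\omega.\tag{10}$$

Suppose the move runs a rule with block $J$. Let $\sigma'$ be the state after the marks and counters are updated, and let $D(o)=V(\sigma')-V(\sigma'\oplus o)$. Round $D$ up to $h$ as in (1). If $\rho_i$ is the probability of reaching item $i$, the value of the move is
$$V(\sigma')+\sum_{i\in J}\rho_i\big(r_i(x'')-\mathbb E D(o_i)\big)-\eta\big(\varphi2^k+v(J)\big).$$
This is at most
$$V(\sigma')+z^+(J)+(2b-\eta)v(J)-4\omega2^k.$$
By (7), the induction hypothesis and $h\ge D$, the score (9) is at least
$$V(\sigma')+z^+(J)-2b\,v(J)-2\omega2^k-\omega(c_L+2^k).$$
Since $\eta\ge4b$, this gives (10).

For a voided rule or a promotion, the tax is again at least $4\omega2^k$. Estimation costs at most $2\omega2^k$, and the increase in $c_L$ costs $\omega2^k$. So (10) holds in these cases too.

Let $u$ be the right side of (10), rounded down to a multiple of $\omega$. If $u>0$, then (10) forces the binary search to return $x_u\ge x'$. In either case $\hat V(a,x,\tau)\ge u\ge V(\sigma)-\omega c_L$. ∎

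## 8. Proof of Theorem 1

Run the dynamic program for each instance of Lemma 2 and each candidate $L$. Keep the run with the largest initial value $\hat V$.

By Lemma 11 and the converse part of Lemma 5, every run yields a real policy with expected reward at least $\hat V-1$. This guarantee does not depend on the guesses being correct.

For the correct guesses, Lemma 11, Proposition 6 and Lemma 5 give
$$\hat V\ \ge\ \operatorname{val}(G_{L+1})\ \ge\ \operatorname{val}(G_0)-\eta2^{L+1}\ \ge\ (1-13\varepsilon)\mathrm{OPT}.$$
Since $1\le\varepsilon\mathrm{OPT}$, the number $\hat V-1$ lies in $[(1-14\varepsilon)\mathrm{OPT},\mathrm{OPT}]$, and the policy earns at least this much.

All lists and tables have size $\exp(\ell^{O_\varepsilon(1)})$ and are computed with exact rational arithmetic. Each binary search takes $O(\log(B+2))$ steps. Since $\ell=O_\varepsilon(\log N)$, rescaling $\varepsilon$ proves the theorem. ∎
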